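\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Kstar}{\mathcal{K}^*_{\partial\Omega}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Weyl's law for the Neumann--Poincar\'e operator on planar rational domains and the exact rate of anomalous plasmon resonance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
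We study the small eigenvalues of the Neumann--Poincar\'e operator on planar domains described by rational conformal maps. The class includes all finite clusters of disjoint disks and all inclusions whose exterior conformal map is a Laurent polynomial, and it approximates every smooth inclusion or core--shell structure. We prove that the number of eigenvalues of modulus greater than $t$ is asymptotic to $\frac{\Ecal}{2\pi}\ln\frac1t$, where $\Ecal$ is the least capacity of a system of cuts that makes the Schwarz function of the boundary single-valued. The extremal potential $\om$ of this problem governs the decay of the eigenfunctions away from the boundary, and the $j$-th eigenfunction has $j+o(j)$ zeros. As an application, we show that at permittivity $-1+i\delta$ a dipole placed at a point $a$ with $\om(a)>0$ dissipates the energy $\delta^{-\om(a)+o(1)}$, and that no other position produces a power-law blow-up. We also prove that the eigenvalues of a smooth Jordan domain other than a disk never decay faster than exponentially.
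\end{abstract}

\tableofcontents

\section{Introduction}

The plasmon resonances of a small particle are determined by the spectrum of the Neumann--Poincar\'e (NP) operator on its boundary. In two dimensions, the part of the spectrum near zero is also responsible for anomalous localized resonance \cite{ACKLM,MN}. For a bounded open set $\Om\subset\mathbb{R}^2$ with smooth boundary $\Gamma$ and outward unit normal $\nu$, the operator is
\begin{equation}\label{def:K}
\Kstar[\psi](x)=\frac1{2\pi}\int_\Gamma\frac{\langle x-y,\nu_x\rangle}{|x-y|^2}\,\psi(y)\,d\ell(y),\qquad x\in\Gamma .
\end{equation}
It is compact and self-adjoint on $H_0^{-1/2}(\Gamma)$ with the energy inner product \cite{KPS}. We list its eigenvalues on this space as $|\lambda_1|\ge|\lambda_2|\ge\cdots$, with multiplicity. In this paper we find the asymptotic behavior of these eigenvalues, of the eigenfunctions and of the associated resonance for a dense class of shapes on which no separation of variables is available.

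Let us recall what is known. In three dimensions the eigenvalues obey a Weyl law whose constant is expressed by the Willmore energy and the Euler characteristic \cite{Miy}. In the plane the operator is smoothing, so its symbol carries no information, and the general results are upper bounds. Polynomial bounds for curves of finite smoothness are given in \cite{JL2,MS}. For analytic curves, Ando, Kang and Miyanishi \cite{AKM} proved exponential decay at a rate given by a Grauert radius. Miyanishi and Suzuki \cite{MS} asked which sequences occur as eigenvalues and what can be said about the zeros of the eigenfunctions, and they bounded the number of zeros by $C|\ln|\lambda_j||$. To our knowledge, the exact exponential rate has been found only where the spectrum can be written down, as for ellipses, annuli and pairs of disks \cite{ACKLM,BT,KPS}. When two disks come into contact, their geometric sequence of eigenvalues gives way to a continuum. Jung and Lim \cite{JL1} obtained the spectral resolution in that case by a M\"obius map and the Fourier transform, and used it to compute resonance rates at permittivities other than $-1$. These explicit methods do not apply to three disks.

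The situation is similar for the resonance at permittivity $-1$. For a concentric shell with radii $r_i<r_e$, the energy dissipated by a dipole blows up when the dipole lies within the critical radius $(r_e^3/r_i)^{1/2}$ \cite{ACKLM,MN}. Analogues are known for ellipses, confocal ellipses and eccentric annuli \cite{AK,CKKL,YL}. For other geometries there are sufficient conditions for blow-up \cite{KLSW,Ng}, but we know of no description of the critical region or of the rate.

In the present paper we treat the following class. Let $\DD$ be the unit disk, and let $f_1,\dots,f_m$ be rational functions, each one-to-one in a neighborhood of $\overline\DD$. Suppose that the domains $Q_k=f_k(\DD)$ have disjoint closures in the Riemann sphere $\widehat\CC$. Put
\[
Q=Q_1\cup\dots\cup Q_m,\qquad W=\widehat\CC\setminus\overline Q,\qquad \Gamma=\p Q=\p W .
\]
We assume that $\infty\notin\Gamma$ and that $\Gamma$ is not a single circle. We call the bounded one of the sets $Q$, $W$ a \emph{rational domain} and denote it by $\Om$. The $Q_k$ are simply connected quadrature domains \cite{AS}. The case $\Om=Q$ includes all finite clusters of disks with disjoint closures. The case $\Om=W$ includes inclusions whose exterior conformal map is a Laurent polynomial, and shells with any number of cores. Truncating the series of the conformal maps shows that rational domains approximate every smooth configuration of these types.

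The Schwarz reflection in $\Gamma$ extends to all of $Q$ as the antiholomorphic map
\begin{equation}\label{def:sigma}
\sigma\big(f_k(\zeta)\big)=f_k\big(1/\overline\zeta\big),\qquad\zeta\in\overline\DD .
\end{equation}
We define
\begin{equation}\label{def:E}
\Ecal=\min\Big\{\int_Q|\nabla\om|^2\ \Big|\ \om\ge0,\ \om=1\text{ on }\Gamma,\ \sigma\text{ maps }\{\om>0\}\text{ one-to-one into }W\Big\}.
\end{equation}
The minimizer is unique. We transplant it to $W$ by means of $\sigma$ and obtain a continuous function $\om:\widehat\CC\to[0,1]$. Its zero set $E$ in $W$ is a finite union of analytic arcs. These arcs are the cuts of least capacity off which the Schwarz function $\overline\sigma$ continues from $\Gamma$ into $W$ as a single-valued function. Our main result is the Weyl law
\begin{equation}\label{intro:weyl}
\#\{j\mid|\lambda_j|>t\}\sim\frac{\Ecal}{2\pi}\ln\frac1t\quad(t\to0),\qquad\text{that is,}\qquad\lim_{j\to\infty}|\lambda_j|^{1/j}=e^{-2\pi/\Ecal}
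\end{equation}
(Theorem \ref{thm:weyl}). We also show that, on the exponential scale, the field of the $j$-th eigenfunction has size $|\lambda_j|^{(1-\om)/2}$ in the region $\{\om>0\}$, and that the eigenfunction has $j+o(j)$ zeros on $\Gamma$ (Theorem \ref{thm:eigenfunctions}). Both statements hold for the full sequence of eigenfunctions.

As an application, we fill $\Om$ with a material of permittivity $-1+i\delta$ and let $u_\delta$ be the potential generated by a dipole at a point $a\notin\overline\Om$. We prove that
\begin{equation}\label{intro:res}
\delta\int_\Om|\nabla u_\delta|^2=\delta^{-\om(a)+o(1)}\quad(\delta\to0)\qquad\text{if }\om(a)>0,
\end{equation}
and that the left side grows more slowly than every power of $1/\delta$ if $\om(a)=0$ (Theorem \ref{thm:resonance}). Thus $\{\om>0\}$ takes the place of the critical disk for a general shape. We make no claim about the invisibility of the source.

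These results are proved for rational domains and not for all analytic curves. Some restriction is needed, at least for \eqref{intro:res}: on a lemniscate the NP operator has a kernel \cite{EKS}, and the energy can then blow up like $\delta^{-1}$. For an arbitrary smooth Jordan domain other than a disk we prove the lower bound $|\lambda_j|\ge e^{-Cj}$ (Theorem \ref{thm:general}).

Several ideas come from earlier work. Cuts of minimal capacity and their symmetry property are due to Stahl \cite{St}. Formula \eqref{intro:weyl} is a counterpart of the theorem of Gonchar and Rakhmanov \cite{GR} on rational approximation; see also Parf\"enov \cite{Pa}. Those results concern Hankel forms, and we do not use them. Our treatment of \eqref{def:E} follows the methods for segregated states and for harmonic maps into trees \cite{CTV,GS}. Comparing a solution with its reflection is the technique of Nguyen \cite{Ng}. The new ingredient is Proposition \ref{prop:key}, a sharp interior bound for potentials that are almost annihilated by the NP operator.

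The paper is arranged as follows. Section 2 collects preliminary facts. Section 3 solves the extremal problem, and Section 4 proves the interior bound. In Section 5 we derive the Weyl law and the behavior of the eigenfunctions. Section 6 deals with the plasmon resonance, and Section 7 with general Jordan domains.

\section{Preliminary: layer potentials and subharmonic functions}

\subsection{The energy space}

The single-layer potential $\Scal[\psi](x)=\frac1{2\pi}\int_\Gamma\ln|x-y|\,\psi(y)\,d\ell(y)$ satisfies
\begin{equation}\label{jump}
\p_\nu\Scal[\psi]\big|^\pm=\Big(\pm\frac12I+\Kstar\Big)[\psi]\quad\text{on }\Gamma,
\end{equation}
where $+$ and $-$ denote the limits from outside and inside $\Om$. Let $\Hcal$ be the space of real functions $p\in H^1(\widehat\CC)$ that are harmonic off $\Gamma$, modulo constants, with $\|p\|^2=\int|\nabla p|^2$. The map $\psi\mapsto\Scal[\psi]$ is an isomorphism of $H_0^{-1/2}(\Gamma)$ onto $\Hcal$, and the energy inner product is the one induced by $\Hcal$ \cite{KPS}. We write $\psi_p$ for the density of $p$. The NP operator corresponds to the operator $\Kcal$ on $\Hcal$ given by
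\begin{equation}\label{form}
\langle\Kcal p,p'\rangle=\frac12\int_{\widehat\CC\setminus\Om}\nabla p\cdot\nabla p'-\frac12\int_\Om\nabla p\cdot\nabla p' .
\end{equation}
Hence a M\"obius map transforms $\Kcal$ into $\pm\Kcal$. The sign changes when the bounded and unbounded sides of $\Gamma$ are exchanged. We denote by $p_j=\Scal[\psi_j]$ orthonormal eigenfunctions for the eigenvalues $\lambda_j$. The eigenvalues $\pm\frac12$ belong to functions that are constant on each $Q_k$, and their total multiplicity is $m-1$.

The symmetry of the planar spectrum is classical, and we need it in the following form.

\begin{lemma}\label{lem:conj}
Let $\Om=W$. If $p$ is an eigenfunction with eigenvalue $\lambda\in(-\frac12,\frac12)$, then there is an eigenfunction $p^*$ with eigenvalue $-\lambda$ such that $\p_zp^*=-i\,\p_zp$ in $W$.
\end{lemma}

\begin{proof}
The function $p$ is harmonic in $Q_k$, so \eqref{jump} shows that $\psi_p$ has mean zero on each $\p Q_k$. Therefore $p$ has single-valued harmonic conjugates in $W$ and in each $Q_k$. Let $p^*$ be the conjugate in $W$, and $-\frac{1-2\lambda}{1+2\lambda}$ times the conjugate in $Q_k$. By \eqref{jump} and the Cauchy--Riemann equations, the tangential derivatives of $p^*$ agree on the two sides of $\Gamma$, so we can choose the additive constants to make $p^*$ continuous. Its normal derivatives from outside and inside are in the ratio $(\frac12-\lambda):(-\frac12-\lambda)$, as required.
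\end{proof}

\subsection{Facts from potential theory}

We allow a subharmonic function to be identically $-\infty$ on a component. Let $v_n$ be subharmonic and locally uniformly bounded above. We call the upper semicontinuous regularization $v$ of $\limsup v_n$ the \emph{upper limit} of the sequence. The following facts are standard \cite{Ho,Ra}.
\begin{itemize}
\item[(P1)] The upper limit is subharmonic. For every compact set $F$ and continuous function $g$, we have $\limsup_n\max_F(v_n-g)\le\max_F(v-g)$ (Hartogs' lemma).
\item[(P2)] There is a subsequence that, on each component, converges to its upper limit in $L^1_{\rm loc}$ or tends to $-\infty$ locally uniformly.
\item[(P3)] The value of a subharmonic function at a point equals its limit superior along any arc ending at that point.
\end{itemize}

Suppose that a harmonic function $R$ in a fixed neighborhood of $\Gamma$ vanishes on $\Gamma$ and satisfies $|\nabla R|\le\Lambda$. Interpolating between $H^{-1/2}(\Gamma)$ and $H^k(\Gamma)$ with $k$ large, we obtain, for every $\eps\in(0,1)$,
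\begin{equation}\label{interp}
\max_\Gamma|\nabla R|\le C_\eps\,\|\p_\nu R\|_{H^{-1/2}(\Gamma)}^{1-\eps}\,\Lambda^\eps .
\end{equation}

Finally, let $U\subset\CC$ be a bounded smooth domain, and let $F\subset U$ be the closure of a smooth open set. Let $\capa(F,U)$ be the Dirichlet integral of the function that is harmonic in $U\setminus F$ and equals $0$ on $F$ and $1$ on $\p U$. The Kolmogorov width $d_k(F,U)$ is the infimum, over complex subspaces $L\subset C(F)$ of dimension $k$, of the largest distance to $L$ of a holomorphic function on $U$ bounded by $1$.

\begin{theorem}[\cite{Wi,ZS}; see also \cite{BN}]\label{thm:width}
We have $\lim_{k\to\infty}k^{-1}\ln d_k(F,U)=-2\pi/\capa(F,U)$.
\end{theorem}

We also use the basic lower bound for widths \cite[Chapter II]{Pi}: if $\sup_U|\phi|\le\Lambda\max_F|\phi|$ for all $\phi$ in a $(k+1)$-dimensional space of holomorphic functions, then $d_k(F,U)\ge1/\Lambda$.

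\section{The Schwarz reflection on a rational domain}

Let $X=\sigma^{-1}(W)\subset Q$. By \eqref{def:sigma}, the map $\sigma:X\to W$ is a proper branched covering of degree $\sum_k\deg f_k\ge2$. We denote by $B$ the finite set of its critical values. Near $\Gamma$, the map $\sigma$ extends to an anticonformal involution that fixes $\Gamma$ and exchanges its two sides.

Since $\Gamma$ is not a circle, there is an open set of points $x\in Q$ with $\sigma(x)\in Q$. In Sections 3--5 we send one of them to $\infty$ by a M\"obius map. Then $X$ and $W$ are bounded and $\Om=W$. This does not affect $\Ecal$ or the moduli of the eigenvalues. The point sent to $\infty$ can be chosen different from any given point, so the local estimates below hold in the original coordinates as well.

In \eqref{def:E} we take $\om\in H^1(Q)$, and the condition on $\sigma$ is understood after a null set has been removed.

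\begin{prop}\label{prop:structure}
The minimum in \eqref{def:E} is attained. Every minimizer $\om$ has the following properties, where $V=\{x\in Q\mid\om(x)>0\}$.
\begin{itemize}
\item[(a)] The function $\om$ is continuous on $\overline Q$ and harmonic in $V$, and $0\le\om<1$ in $Q$. The map $\sigma$ is a bijection of $V$ onto $W\setminus E$, where $E\subset W$ is compact and nonempty. The function $w$ that equals $\om\circ(\sigma|_V)^{-1}$ on $W\setminus E$, $0$ on $E$ and $1$ on $\Gamma$ is continuous.
\item[(b)] At each point of $E$ there is a centered conformal coordinate $\tau$ in which $w=|\im\tau^{k/2}|$ for an integer $k\ge1$.
\item[(c)] All but finitely many points of $E$ are \emph{regular}. This means that the point is not in $B$, that $k=2$, and that $(\sigma|_V)^{-1}$ is given by two different local inverses of $\sigma$ on the two sides of $E$.
\end{itemize}
\end{prop}

\begin{proof}
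A cutoff function supported near $\Gamma$ is admissible. Admissibility means that $\om=0$ a.e.\ off $X$ and that $(\om\circ\iota_i)(\om\circ\iota_j)=0$ a.e.\ for any two different local inverses $\iota_i,\iota_j$ of $\sigma$. These conditions survive a.e.\ convergence, so a minimizer exists. Truncation shows that $\om\le1$. Put
\[
\om_i=\om\circ\iota_i,\qquad w=\sum_i\om_i,\qquad\widehat\om_i=\om_i-\sum_{j\ne i}\om_j .
\]
At almost every point at most one $\om_i$ is nonzero. Hence $w\in H^1(W)$ and $\int_W|\nabla w|^2=\Ecal$.

\emph{Outer variations.} For a test function $\eta\ge0$ in $Q$ and $t>0$, the function $(\om-t\eta)_+$ is admissible. It follows that $\om$ is subharmonic in $Q$. Next, let $\eta\ge0$ be a test function in an open subset of $W\setminus B$ on which $\iota_i$ is single-valued. Replace $\om_i$ by $(\widehat\om_i+t\eta)_+$, and every other $\om_j$ by $(\om_j-t\eta)_+$. The new function is admissible, and its energy over this open set is $\int|\nabla(\widehat\om_i+t\eta)|^2$. Thus $\widehat\om_i$ is superharmonic there.

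Let $\iota_1$ be the inverse given by the reflection in thin annuli of $W$ adjacent to $\Gamma$. Then $\om_1$ has trace $1$ on $\Gamma$. Since $\om_1(w-\om_1)=0$, the function $\widehat\om_1$ also has trace $1$. It is superharmonic and at least $-1$, so it is positive near $\Gamma$. Consequently $w=\om_1=\widehat\om_1$ is harmonic near $\Gamma$, and the other $\om_j$ vanish there.

\emph{Inner variations.} The flow of a vector field compactly supported in $W\setminus B$ lifts to $X$, and composition with the lift preserves admissibility. So $\int_W|\nabla w|^2$ is stationary under such flows, which means that $q=(\p_zw)^2$ is holomorphic in $W\setminus B$. As $q$ is integrable, it has at most simple poles at $B$. Therefore $w$ is continuous, and locally Lipschitz off $B$. Since $|\nabla\om|\le|\nabla(w\circ\sigma)|$, the function $\om$ is continuous on $X$. By the preceding paragraph it is continuous on $\overline Q$.

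It follows that $\sigma$ is a bijection of the open set $V$ onto $W\setminus E$, where $E=\{w=0\}$ is compact. In $V$, the function $\om$ is locally of the form $\widehat\om_i\circ\sigma$ away from finitely many points, so it is harmonic. If $\om=1$ at a point of $Q_k$, then $\om\equiv1$ on $Q_k$, and $\sigma$ maps $Q_k$ one-to-one into $W$. Since $\sigma(Q_k)\supset\widehat\CC\setminus\overline{Q_k}$, this forces $m=1$ and $\deg f_1=1$, which is excluded. Thus $\om<1$ in $Q$, $E\ne\emptyset$ and $q\not\equiv0$. This proves (a).

\emph{Local structure.} Let $q$ have order $k-2\ge-1$ at a point of $E$. There is a centered coordinate $\tau$ in which $4q\,dz^2=-(d\tau^{k/2})^2$ \cite[Section 6]{Str}. The rays on which $\tau^{k/2}$ is real divide a small disk into $k$ sectors. A branch $\zeta=x+iy$ of $\tau^{k/2}$ maps each sector onto an upper half-disk, where $\p_xw=0$ and $|\p_yw|=1$ a.e. Hence $w$ vanishes on the rays and depends only on $y$ in each sector. It is affine on every interval of $y$ where it is positive, so it cannot return to zero. Thus $w=y$, which is (b).

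Only finitely many points of $E$ lie in $B$ or have $k\ne2$. If the same inverse $\iota_i$ served on both sides at another point, we would have $\widehat\om_i=|y|$. This function is not superharmonic, and (c) follows.
\end{proof}

From now on we set $\om=w$ on $W$, and we write
\[
Y=\{\om>0\}=V\cup\Gamma\cup(W\setminus E),\qquad Z=Q\setminus V .
\]
The map $\iota$ that equals $\sigma$ on $V\cup\Gamma$ and $(\sigma|_V)^{-1}$ on $W\setminus E$ is an anticonformal involution of $Y$, and $\om\circ\iota=\om$. Every component of $Y$ meets $\Gamma$, by the maximum principle. The set $\p Z$ is compact in $X$, and $\sigma(\p Z)=E$.

We call a point of $\p Z$ regular if its image is regular. Near such a point there is a conformal or anticonformal coordinate $\zeta=x+iy$ in which
\begin{equation}\label{local}
\om\circ\sigma=|y|,\qquad V=\{y>0\},\qquad Z=\{y\le0\}.
\end{equation}
Near any other point of $\p Z$ we have $\om\circ\sigma=|\im\tau^{k/2}|$ for some $k$ and some such coordinate $\tau$. Each of the $k$ sectors lies in $V$ or in $Z$, and at least one lies in $V$. The two rays bounding a sector in $V$ consist of regular points, so the adjacent sectors lie in $Z$.

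By Green's formula, $\Ecal$ is the flux of $\om$ through $\Gamma$. For every regular value $s\in(0,1)$ of $\om$, it follows that
\begin{equation}\label{capacities}
\capa\big(W\cap\{\om\le s\},\,W\big)=\capa\big(\overline W,\,W\cup\{\om>s\}\big)=\frac{\Ecal}{1-s}.
\end{equation}

\section{Layer potentials with small spectral parameter}

For $p\in\Hcal$ we define a function $D[p]$ on $X\cup Y$ by
\[
D[p]=p-p\circ\sigma\quad\text{on }X,\qquad D[p]=p-p\circ\iota\quad\text{on }Y .
\]
It is odd with respect to $\iota$, and it is harmonic in $X\cup Y$ by the reflection principle. The reflection reverses normal derivatives, so \eqref{jump} gives
\begin{equation}\label{cauchy}
D[p]=0,\qquad\p_\nu D[p]=2\,\Kstar[\psi_p]\quad\text{on }\Gamma .
\end{equation}
If $\|p\|=1$ and $\|\Kcal p\|\le t$, the two-constants theorem only bounds $\nabla D[p]$ by roughly $t^{\om}$. The extremal property of $\om$ gives much more.

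\begin{prop}\label{prop:key}
Let $\eps>0$, and let $F_1\subset\CC\setminus\Gamma$ and $F_2\subset Y$ be compact. There is a constant $C$ such that, whenever $0<t\le1$ and $p\in\Hcal$ satisfies $\|\Kcal p\|\le t\|p\|$,
\begin{align}
|\nabla p|&\le C\,t^{(1-\om)/2-\eps}\,\|p\|\quad\text{on }F_1,\label{key1}\\
|\nabla D[p]|&\le C\,t^{(1+\om)/2-\eps}\,\|p\|\quad\text{on }F_2.\label{key2}
\end{align}
\end{prop}

\begin{proof}
Suppose not. Then there are $p_n$ and $t_n=e^{-2N_n}$, with $\|p_n\|=1$ and $\|\Kcal p_n\|\le t_n$, that violate one of the estimates with $C=n$. Write $D_n=D[p_n]$. By interior estimates, $\nabla p_n$ is locally uniformly bounded in $Q\cup W$, and $\nabla D_n$ in $X\cup Y$. Hence $N_n\to\infty$.

Let $v$ be the upper limit of $N_n^{-1}\ln|\p_zp_n|$ on $Q\cup W$, and let $u$ be that of $N_n^{-1}\ln|\p_zD_n|$ on $X\cup Y$. (The function $\p_zp_n$ is holomorphic at $\infty$.) Both $v$ and $u$ are subharmonic and nonpositive, and $u\circ\iota=u$ on $Y$. By (P1), we reach a contradiction once we show that
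\begin{equation}\label{goal}
v\le\om-1\quad\text{on }Q\cup W,\qquad u\le-1-\om\quad\text{on }Y .
\end{equation}
From $D_n=p_n-p_n\circ\sigma$ we obtain
\begin{equation}\label{tropical}
\text{each of }\ u,\ v,\ v\circ\sigma\ \text{ is at most the maximum of the other two on }X .
\end{equation}
This is immediate away from the critical points of $\sigma$, and it extends to those points by (P3).

\smallskip
\emph{Step 1: the bound in $V$.} By \eqref{cauchy} and \eqref{interp}, we have $|\nabla D_n|\le C_\kappa t_n^{1-\kappa}$ on $\Gamma$ for every $\kappa\in(0,1)$. The two-constants theorem in thin annuli on either side of $\Gamma$ then gives $u\le-2$ on $\Gamma$. Set
\[
\alpha=\max\Big(-2,\ \max_{\p Z}u\Big)\in[-2,0].
\]
The maximum principle in $V$ yields
\begin{equation}\label{uV}
u\le\alpha-(2+\alpha)\,\om\le\alpha\quad\text{on }\overline V .
\end{equation}

\emph{Step 2: $v\le\alpha$ on $Z\cup E$.} Let $\beta=\max_{Z\cup E}v$, and suppose that $\beta>\alpha$. Take $s>0$ small, with $3s$ a regular value of $\om$, and put
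\[
G_n=\max_{\{\om\le3s\}}|\nabla p_n|,\qquad H_n=\max_{\overline V}|\nabla D_n| .
\]
Below, $C$ may depend on $s$ but not on $n$. Since $D_n=0$ on $\Gamma$, integration along paths shows that $|D_n|\le CH_n$ on any fixed compact subset of $Y$.

The set $\{\om<3s\}$ has finitely many components. Call two of them linked if $\iota$ maps a point of one into the other, and consider the equivalence classes generated by this relation. On the union of each class, let $c_n$ be the value of $p_n$ at a fixed point of that union. Then $c_n$ is locally constant and $c_n\circ\iota=c_n$. The function $p_n$ changes by at most $CG_n$ along a fixed path in a component, and by at most $CH_n$ from a fixed point to its image under $\iota$. Hence
\[
|p_n-c_n|\le C(G_n+H_n)\quad\text{on }\{s\le\om\le2s\}.
\]

Let $\eta$ be a smooth function of $\om$ that equals $1$ for $\om\le s$ and $0$ for $\om\ge2s$. By harmonicity,
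\[
\int_Q\nabla p_n\cdot\nabla\big(\eta(p_n-c_n)\big)=0=\int_W\nabla p_n\cdot\nabla\big(\eta(p_n-c_n)\big).
\]
Since $E$ has zero area, we can transfer the second integral to $V$ by means of $\sigma$. We subtract it from the first and use $p_n=p_n\circ\sigma+D_n$. This gives
\[
\int_Z|\nabla p_n|^2=-\int_V\Big[\nabla D_n\cdot\nabla\big(\eta(p_n-c_n)\big)+\nabla(p_n\circ\sigma)\cdot\nabla(\eta D_n)\Big]\le CH_n(G_n+H_n).
\]
By (P1), \eqref{uV} and interior estimates, it follows that $2v\le\alpha+\max_{\{\om\le3s\}}v$ in the interior of $Z$. Letting $s\to0$, we obtain $v\le(\alpha+\beta)/2$ there.

By (P3) and \eqref{local}, the same bound holds at the regular points of $\p Z$. Every other point of $\p Z$ is the end of an arc of regular points, so the bound holds on all of $Z$. Each point of $E$ is $\sigma(x)$ for some $x\in\p Z$, and \eqref{tropical} gives $v(\sigma(x))\le\max(u(x),v(x))\le(\alpha+\beta)/2$. Thus $\beta\le(\alpha+\beta)/2$, which is a contradiction.

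Therefore $v\le\alpha$ on $Z\cup E$. The maximum principle in $V$ and in $W\setminus E$ now gives
\begin{equation}\label{vall}
v\le\alpha(1-\om)\quad\text{on }Q\cup W .
\end{equation}

\emph{Step 3: $\alpha\le-1$.} Suppose that $\alpha>-1$. Then $u(x_0)=\alpha$ for some $x_0\in\p Z$. By \eqref{uV}, \eqref{tropical} and \eqref{vall},
\begin{equation}\label{slopes}
u-\alpha\le-(2+\alpha)\,\om\circ\sigma\quad\text{on }V,\qquad u-\alpha\le-\alpha\;\om\circ\sigma\quad\text{on }X\cap Z .
\end{equation}
Let $x$ be a regular point of $\p Z$, and suppose that \eqref{local} holds in the $\zeta$-disk of radius $r$ about $x$. The mean of the positive part of $y$ over the boundary circle is $r/\pi$. So the sub-mean value inequality gives
\begin{equation}\label{gain}
u(x)-\alpha\le-\frac{2(1+\alpha)}{\pi}\,r<0 .
\end{equation}
Thus $x_0$ is not regular.

Take a sector at $x_0$ that lies in $V$, and identify it with a half-disk $\{|\zeta|<\rho,\ y>0\}$ by means of $\zeta=\tau^{k/2}$. Here $\rho$ is small. At the points of its two bounding rays we may apply \eqref{gain} with $r=|\zeta|/2$. Hence $u-\alpha\le-c|\zeta|$ on the rays, for some $c>0$. On the closed semicircle $|\zeta|=\rho$, the upper semicontinuous function $u-\alpha$ is negative, so it has a negative maximum. The function
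\[
b(\zeta)=y\ln\frac{\rho}{|\zeta|}+x\Big(\frac\pi2-\arg\zeta\Big)
\]
is harmonic in the half-disk, continuous on its closure, and equal to $\frac\pi2|\zeta|$ on the rays. Its second term is nonnegative. By the maximum principle, there is $c'>0$ such that
\[
u-\alpha\le-c'b\le-c'y\ln\frac{\rho}{|\zeta|}\quad\text{in this sector.}
\]
In all other sectors, \eqref{slopes} gives $u-\alpha\le|\zeta|$. Averaging over a circle $|\tau|=\text{const}$, we find that
\[
0=u(x_0)-\alpha\le|\zeta|\Big(1-c''\ln\frac{\rho}{|\zeta|}\Big)
\]
with $c''>0$. This is false for small $|\zeta|$.

So $\alpha\le-1$, and \eqref{goal} follows from \eqref{uV} and \eqref{vall}.
\end{proof}

Letting $t\to0$ in \eqref{key1}, we see that \emph{the NP operator on a rational domain is injective}.

\section{Spectral asymptotics of the NP operator on a rational domain}

\subsection{Weyl's law}

We first continue the eigenfunctions across the boundary.

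\begin{lemma}\label{lem:continuation}
If $|\lambda_j|<\frac12$, then $\p_zp_j|_W$ extends to a holomorphic function $\phi_j$ in $W\cup Y$. For every $\eps>0$ and every compact set $F\subset V$,
\begin{equation}\label{growth}
|\phi_j|\le C\,|\lambda_j|^{-(1-\om)/2-\eps}\quad\text{on }F,
\end{equation}
with $C$ independent of $j$.
\end{lemma}

\begin{proof}
By \eqref{jump} and \eqref{cauchy}, the function
\begin{equation}\label{extension}
p_j\circ\sigma+\Big(1-\frac1{2\lambda_j}\Big)D[p_j]\quad\text{in }V
\end{equation}
has the same Cauchy data on $\Gamma$ as $p_j|_W$. It is therefore the harmonic continuation of $p_j|_W$. The bound follows from \eqref{key2} with $t=|\lambda_j|$.
\end{proof}

\begin{theorem}\label{thm:weyl}
Let $\Om$ be a rational domain, and let $n(t)=\#\{j\mid|\lambda_j|>t\}$. Then
\[
\lim_{t\to0}\frac{n(t)}{\ln(1/t)}=\frac{\Ecal}{2\pi}.
\]
Equivalently, $\lim_{j\to\infty}|\lambda_j|^{1/j}=e^{-2\pi/\Ecal}$.
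\end{theorem}

\begin{proof}
Let $n_+(t)$ be the number of eigenvalues in $(t,\frac12)$. By Lemma \ref{lem:conj}, $n(t)=2n_+(t)+O(1)$. Fix a regular value $s\in(0,1)$ of $\om$, and let $\eps>0$ be small.

\emph{Lower bound.} Let $F=W\cap\{\om\le s\}$, and let $\phi$ be holomorphic in $W$ with $|\phi|\le1$. Fix a point $a_k$ in each bounded $Q_k$. After subtracting from $\phi$ a combination of the functions $(z-a_k)^{-1}$ with bounded coefficients, we obtain a function with a single-valued primitive. This function equals $\p_zp$ in $W$ for some $p\in\Hcal$ with $\|p\|\le C$.

Write $p=p'+p''$, where $p'$ is the projection on the eigenfunctions with $|\lambda_j|>t$. By \eqref{key1}, $|\p_zp''|\le Ct^{(1-s)/2-\eps}$ on $F$. By Lemma \ref{lem:conj}, $\p_zp'|_W$ lies in a complex space of dimension at most $n_+(t)+m$ that does not depend on $\phi$. Hence
\[
d_{n_+(t)+2m}(F,W)\le C\,t^{(1-s)/2-\eps}.
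\]
Theorem \ref{thm:width} and \eqref{capacities} show that $n_+(t)\to\infty$ and that
\[
\frac{2\pi(1-s)}{\Ecal}\,\liminf_{t\to0}\frac{n_+(t)}{\ln(1/t)}\ge\frac{1-s}2-\eps .
\]

\emph{Upper bound.} Let $U=W\cup\{\om>s\}$, and consider the $k=n_+(t)$ functions $\phi_j$ with $t<\lambda_j<\frac12$. By \eqref{form}, eigenfunctions that are orthogonal in $\Hcal$ have orthogonal gradients in $L^2(W)$. Applying this also to the conjugate eigenfunctions of Lemma \ref{lem:conj}, we see that these $\phi_j$ are orthogonal in the complex space $L^2(W)$. Their squared norms $\frac14(\frac12-\lambda_j)$ are bounded below. By \eqref{growth} on $\p U$ and the maximum principle, every $\phi$ in their span satisfies
\[
\sup_U|\phi|\le C\sqrt k\;t^{-(1-s)/2-\eps}\,\|\phi\|_{L^2(W)}\le C\sqrt k\;t^{-(1-s)/2-\eps}\max_{\overline W}|\phi| .
\]
Thus $d_{k-1}(\overline W,U)\ge c\,k^{-1/2}t^{(1-s)/2+\eps}$. Theorem \ref{thm:width} and \eqref{capacities} now give
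\[
\frac{2\pi(1-s)}{\Ecal}\,\limsup_{t\to0}\frac{n_+(t)}{\ln(1/t)}\le\frac{1-s}2+\eps .
\]
Letting $\eps\to0$, we obtain $n_+(t)\sim\frac{\Ecal}{4\pi}\ln\frac1t$, and the theorem follows.
\end{proof}

\subsection{Eigenfunctions}

\begin{theorem}\label{thm:eigenfunctions}
Let $\Om$ be a rational domain. As $j\to\infty$, the following holds.
\begin{itemize}
\item[(a)] We have $\dfrac{\ln|\nabla p_j|}{\ln|\lambda_j|}\to\dfrac{1-\om}2$ in $L^1_{\rm loc}$ on the set $\{z\in\CC\mid0<\om(z)<1\}$.
\item[(b)] The density $\psi_j$ has $j+o(j)$ zeros on $\Gamma$, whether or not they are counted with multiplicity.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Put $N_j=\frac12\ln(1/|\lambda_j|)$. By (P2), every subsequence has a further subsequence along which
\[
N_j^{-1}\ln|\p_zp_j|\to v,\qquad N_j^{-1}\ln|\p_zD[p_j]|\to u,\qquad N_j^{-1}\ln|\phi_j|\to h
\]
on $Q\cup W$, $X\cup Y$ and $W\cup Y$, respectively. Here $h=v$ on $W$, and \eqref{goal} and \eqref{tropical} hold.

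Let $g=\om-1$ on $Y\setminus V$ and $g=1-\om$ on $V$. This function is harmonic in $Y$, by reflection. By \eqref{goal} and \eqref{growth}, we have $h\le g$. Since $\|\phi_j\|_{L^2(W)}$ is bounded below, so is $\max_\Gamma|\phi_j|$. By (P1), $h=0=g$ at some point of $\Gamma$. The maximum principle shows that $h=g$ on a component of $Y$. We call a component with this property good.

In the part of $V$ that lies in a good component, we have $h>0\ge v\circ\sigma$. So \eqref{extension} gives $u=h-2=-1-\om$ there. Consider a regular point of $E$, with $\om=|y|$ near it, such that the side $y>0$ lies in a good component. Let $\iota_+$ be the local inverse of $\sigma$ that maps this side into $V$. Then $u\circ\iota_+=-1-y$ for $y>0$. The side $y<0$ is mapped into $Z$, so there
\[
u\circ\iota_+\le\max(v\circ\iota_+,\,v)\le\max(-1,\,-1-y)=-1-y .
\]
By the maximum principle, $u\circ\iota_+=-1-y$ on both sides. For $y<0$ this exceeds $v\circ\iota_+$, and \eqref{tropical} forces $v=-1-y=g$. Hence the side $y<0$ also lies in a good component.

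The set $W$ remains connected when finitely many points are removed, so every component is good. Thus $v=\om-1$ on $W\setminus E$. On $V$ we have $v\circ\sigma=\om-1>u$, and \eqref{tropical} gives $v=\om-1$. These limits do not depend on the subsequence, and (a) follows.

(b) Fix $k$, and let $\Ecal_k$ be the flux of $\om$ through $\p Q_k$, so that $\sum_k\Ecal_k=\Ecal$. In an annulus around the unit circle, define
\[
\Phi_j(\zeta)=\zeta f_k'(\zeta)\,\phi_j(f_k(\zeta)),\qquad\Phi_j^*(\zeta)=\overline{\Phi_j(1/\overline\zeta)} .
\]
By \eqref{jump}, the zeros of $\psi_j$ on $\p Q_k$ are those of $\Phi_j+\Phi_j^*=2\re\Phi_j$ on the unit circle. We have just shown that $N_j^{-1}\ln|\Phi_j|\to g\circ f_k$ in $L^1_{\rm loc}$. Since $g$ is odd and vanishes only on $\Gamma$, it follows that $N_j^{-1}\ln|\Phi_j+\Phi_j^*|\to|g\circ f_k|$ in measure, and hence in $L^1_{\rm loc}$ by (P2).

The means of these two sequences over $|\zeta|=r$ are convex functions of $\ln r$. They converge to $-\frac{\Ecal_k}{2\pi}\ln r$ and $\frac{\Ecal_k}{2\pi}|\ln r|$, respectively. By Jensen's formula and the second limit, the number of zeros on the circle, with multiplicity, is at most $N_j\Ecal_k/\pi+o(N_j)$.

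By the first limit, the winding numbers of $\Phi_j$ on circles just inside and just outside the unit circle are both $-N_j\Ecal_k/(2\pi)+o(N_j)$. Their sum is the winding number of the unimodular function $\Phi_j/\Phi_j^*$ on the unit circle. This function therefore takes the value $-1$ at no fewer than $N_j\Ecal_k/\pi-o(N_j)$ distinct points. Summing over $k$, we find $N_j\Ecal/\pi+o(N_j)$ zeros. This equals $j+o(j)$ by Theorem \ref{thm:weyl}.
\end{proof}

\subsection{Uniqueness and examples}

The proofs in Sections 4 and 5 use only the properties (a)--(c) of Proposition \ref{prop:structure}. If two functions have these properties, then Theorem \ref{thm:eigenfunctions}\,(a) for one and \eqref{key1} for the other show that each is bounded by the other. So \emph{the minimizer is unique, and it is the only function with these properties}. This lets us identify $E$ by symmetry. Indeed, if the two normal derivatives of $w$ agree along $E$, then $(\p_zw)^2$ is meromorphic, and (b) follows as in the proof of Proposition \ref{prop:structure}.

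For the shell $r_i<|z|<r_e$, the set $E$ is the circle $|z|=\sqrt{r_ir_e}$, and $\Ecal=8\pi/\ln(r_e/r_i)$. This agrees with the known double eigenvalues $\pm\frac12(r_i/r_e)^n$.

For $m\ge2$ equal disjoint disks centered at the $m$-th roots of unity, $E$ consists of the $m$ rays from the origin that separate neighboring disks. Hence $\Ecal$ is $m$ times the capacity of one disk in its sector. It tends to infinity as the gaps close, which is consistent with the continuous spectrum found in \cite{JL1} for touching disks.

Finally, let $\Om$ have the exterior conformal map $\zeta+c\,\zeta^{-k}$, with $c>0$ small. Let $E$ be the star that joins $0$ to the $k+1$ finite critical values, whose modulus is $(1+\frac1k)(kc)^{1/(k+1)}$. The inverse map is single-valued off $E$, and it jumps across $E$ because it is not rational. By symmetry, $E$ is the extremal cut. As $c\to0$, the number $e^{-2\pi/\Ecal}$ is asymptotic to the logarithmic capacity of the star, so
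\[
\lim_{j\to\infty}|\lambda_j|^{1/j}=\big(1+o(1)\big)\Big(1+\frac1k\Big)\Big(\frac{kc}{4}\Big)^{1/(k+1)}\quad\text{as }c\to0 .
\]
For $k=1$ this recovers the value $\sqrt c$ of the ellipse.

\section{Plasmon resonance on a rational domain}

We return to the original coordinates, so that $\Om$ is either $Q$ or $W$. Let $a\in\mathbb{R}^2\setminus\overline\Om$ and $\mathbf b\in\mathbb{R}^2\setminus\{0\}$. We consider the problem
\[
\nabla\cdot\epsilon\nabla u_\delta=\mathbf b\cdot\nabla\delta_a\quad\text{in }\mathbb{R}^2,\qquad u_\delta(x)\to0\quad\text{as }|x|\to\infty,
\]
where $\delta_a$ is the Dirac mass at $a$, $\epsilon=-1+i\delta$ in $\Om$, and $\epsilon=1$ elsewhere. With $F(x)=\frac1{2\pi}\mathbf b\cdot\nabla\ln|x-a|$, the solution is
\[
u_\delta=F+\Scal[\varphi_\delta],\qquad(\mu_\delta I-\Kstar)[\varphi_\delta]=\p_\nu F,\qquad\mu_\delta=\frac{i\delta}{2(-2+i\delta)} .
\]
For real $\lambda$ and small $\delta$, the quantity $|\mu_\delta-\lambda|^2$ is comparable to $\lambda^2+\delta^2$.

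Expand $\p_\nu F=\sum_jc_j\psi_j$. Green's formula and \eqref{jump} give
\[
c_j=-\int_\Gamma p_j\,\p_\nu F\,d\ell=\Big(\frac12-\lambda_j\Big)\int_\Gamma F\psi_j\,d\ell=-\Big(\frac12-\lambda_j\Big)\,\mathbf b\cdot\nabla p_j(a).
\]
In particular, $c_j=0$ if $\lambda_j=\frac12$. By \eqref{form}, we have
\begin{equation}\label{energy}
\int_\Om|\nabla(u_\delta-F)|^2=\sum_j\Big(\frac12-\lambda_j\Big)\frac{c_j^2}{|\mu_\delta-\lambda_j|^2}\asymp\sum_j\frac{c_j^2}{\lambda_j^2+\delta^2}.
\end{equation}
So the resonance is determined by the distribution function
\[
T(t)=\sum_{|\lambda_j|\le t}c_j^2 .
\]

\begin{lemma}\label{lem:T}
For every $\eps>0$ we have $T(t)\le C_\eps t^{1-\om(a)-\eps}$ for $0<t\le1$. If $\om(a)>0$, then $T(t)=t^{1-\om(a)+o(1)}$ as $t\to0$.
\end{lemma}

\begin{proof}
The sum $\sum_{|\lambda_j|\le t}(\mathbf b\cdot\nabla p_j(a))^2$ is the maximum of $(\mathbf b\cdot\nabla p(a))^2$ over the unit vectors $p$ in the corresponding spectral subspace. The upper bound therefore follows from \eqref{key1}.

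Suppose that $\om(a)>0$. We use a M\"obius coordinate $z$ normalized as in Section 3, in which $Y$ is bounded. Define
\[
R_t=\frac12(F-F\circ\iota)-\sum_{|\lambda_j|>t}\frac{c_j}{2\lambda_j}\,D[p_j].
\]
This function is harmonic in $Y\setminus\{a,\iota(a)\}$. At $a$, the function $\p_zR_t$ has a double pole whose coefficient does not depend on $t$. By \eqref{cauchy}, $R_t$ vanishes on $\Gamma$ and has the normal derivative $\sum_{|\lambda_j|\le t}c_j\psi_j$. The $H^{-1/2}$ norm of this derivative is at most $CT(t)^{1/2}$.

Fix a regular value $s\in(0,\om(a))$, and let $\eps>0$ be small. Proposition \ref{prop:key} gives
\[
|c_j|\le C|\lambda_j|^{(1-\om(a))/2-\eps},\qquad|\nabla D[p_j]|\le C|\lambda_j|^{(1+s)/2-\eps}\quad\text{on }\{\om\ge s\}.
\]
By Theorem \ref{thm:weyl}, the sum in $R_t$ has $O(\ln\frac1t)$ terms. Its gradient is thus at most $Ct^{-(\om(a)-s)/2-3\eps}$ on $\{\om\ge s\}$. In particular, $|\nabla R_t|\le C/t$ near $\Gamma$, and \eqref{interp} gives
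\[
|\nabla R_t|\le C\,T(t)^{(1-\eps)/2}\,t^{-\eps}\quad\text{on }\Gamma .
\]

We apply the two-constants theorem to the holomorphic function $(z-a)^2\p_zR_t$ in the part of $\{s<\om<1\}$ on the same side of $\Gamma$ as $a$. There the harmonic measure of $\Gamma$ at $a$ is $\theta=(\om(a)-s)/(1-s)$. We obtain
\[
1\le C\,\big(T(t)^{(1-\eps)/2}\,t^{-\eps}\big)^{\theta}\,\big(t^{-(\om(a)-s)/2-3\eps}\big)^{1-\theta}.
\]
Since $(1-\theta)(\om(a)-s)=\theta(1-\om(a))$, this implies
\[
T(t)^{(1-\eps)/2}\ge c\,t^{(1-\om(a))/2+\eps+3\eps/\theta}.
\]
As $\eps$ is arbitrary, the lemma follows.
\end{proof}

\begin{theorem}\label{thm:resonance}
Let $\Om$ be a rational domain, and let $P_\delta=\delta\int_\Om|\nabla u_\delta|^2$. If $\om(a)>0$, then
\[
\lim_{\delta\to0}\frac{\ln P_\delta}{\ln(1/\delta)}=\om(a).
\]
If $\om(a)=0$, then $P_\delta=O(\delta^{-\eps})$ for every $\eps>0$.
\end{theorem}

\begin{proof}
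We split the last sum in \eqref{energy} into the range $|\lambda_j|\le\delta$ and the dyadic ranges above $\delta$. The upper bound of Lemma \ref{lem:T} shows that the sum is at most $C\delta^{-1-\om(a)-\eps}$. It is also at least $T(\delta)/(2\delta^2)$, which equals $\delta^{-1-\om(a)+o(1)}$ if $\om(a)>0$. Since $\nabla F\in L^2(\Om)$, both assertions follow.
\end{proof}

For the concentric shell and $|a|>r_e$, we have
\[
\om(a)=\max\Big(0,\ 1-\frac{2\ln(|a|/r_e)}{\ln(r_e/r_i)}\Big).
\]
This is positive exactly when $|a|<(r_e^3/r_i)^{1/2}$, so we recover the critical radius of \cite{ACKLM,MN}. For a cluster of disks the dipole lies in $W$. In that case the energy blows up at a power rate for every position of the dipole off the arcs $E$.

\section{Analysis of the NP operator on general Jordan domains}

In this section $\Om$ is a bounded Jordan domain with $C^{1,\gamma}$ boundary, and $f:\DD\to\Om$ is a conformal map. We use a theorem of Bergman and Schiffer \cite{BS,Sch}: the positive eigenvalues of $2\Kstar$ on $H_0^{-1/2}(\p\Om)$ are the nonzero singular values of the integral operator on $L^2(\DD)$ with the kernel
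\[
L(z,w)=\frac1\pi\bigg(\frac{f'(z)f'(w)}{(f(z)-f(w))^2}-\frac1{(z-w)^2}\bigg).
\]
We write $s_n$ for singular values in decreasing order.

\begin{theorem}\label{thm:general}
If $\Om$ is not a disk, there is a constant $C$ such that $|\lambda_j|\ge e^{-Cj}$ for all $j\ge1$.
\end{theorem}

\begin{proof}
For disjoint closed sets $U$ and $U'$, let $A(U,U')$ be the operator from $L^2(U')$ to $L^2(U)$ with the kernel $\pi^{-1}(z-w)^{-2}$. Its singular values are M\"obius invariant, and they increase with $U$ and $U'$. For $U=\{|z|\le q\}$ and $U'=\{|w|\ge1\}$, expanding the kernel in powers of $z/w$ gives $s_n=q^n$. Hence two disks with distinct centers $z_0,w_0$ and radii $r,r'\to0$ give $s_n=q^n$ with $q\sim rr'/|z_0-w_0|^2$.

Consider the holomorphic function
\[
\kappa(z,w)=\frac{f'(z)f'(w)(z-w)^2}{(f(z)-f(w))^2}.
\]
If $|\kappa|\equiv1$, then $\kappa\equiv1$, the Schwarzian derivative of $f$ vanishes, and $\Om$ is a disk. So there are points $z_0\ne w_0$ with $|\kappa(z_0,w_0)|\ne1$. Let $U,U'$ be disks of small radius $r$ about these points. The set $f(U)$ lies between two concentric disks with radii $(1+o(1))|f'(z_0)|r$, and similarly for $f(U')$. For a fixed small $r$, we can therefore label the operators $A(U,U')$ and $A(f(U),f(U'))$ as $A_1,A_2$ in such a way that
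\[
s_n(A_1)\ge q_1^n,\qquad s_n(A_2)\le q_2^n\quad\text{for all }n,\qquad\text{where }0<q_2<q_1<1 .
\]
After a unitary change of variables by $f$, their difference is, up to sign, a compression of the operator with kernel $L$. Choose an integer $k$ such that $q_2^k<q_1^{k+1}$. Then, for all large $n$,
\[
s_n(L)\ge s_n(A_1-A_2)\ge s_{(k+1)n}(A_1)-s_{kn}(A_2)\ge\frac12\,q_1^{(k+1)n}.
\]
Since the sequence $|\lambda_j|$ is nonincreasing, the theorem follows.
\end{proof}

Together with the upper bound of \cite{AKM}, this shows that $\ln(1/|\lambda_j|)$ is comparable to $j$ for every analytic Jordan curve other than a circle. Whether $|\lambda_j|^{1/j}$ converges for every such curve remains open.

\end{document}
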